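# Minimal hypersurfaces for log-correlated Gaussian fields in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h_n$ be the white-noise approximations of a log-correlated Gaussian field $h$ on $\mathbb R^d$, $d\ge3$. We prove that for all sufficiently small $\xi>0$, the rescaled hypersurface area functionals of the Riemannian metrics $e^{2\xi h_n}|dx|^2$ converge in probability, without passing to a subsequence. The limit is a non-degenerate local function of $h$ which satisfies Weyl scaling and an exact scaling relation. For any prescribed boundary, the least-area hypersurfaces converge in the Hausdorff distance to the unique solution of the limiting Plateau problem. This solution has Hausdorff dimension strictly between $d-1$ and $d$. This answers a question of Ding, Gwynne and Zhuang in codimension one, for small $\xi$.

## 1 Introduction

Let $h$ be a log-correlated Gaussian field on $\mathbb R^d$. Two aspects of the formal metric tensor $e^{2\xi h}|dx|^2$ have been studied in depth. Its volumes are described by Gaussian multiplicative chaos [Kah]. Its distances are described in the plane by the Liouville quantum gravity (LQG) metric [DDDF, GM]. In higher dimensions, Ding, Gwynne and Zhuang [DGZ] proved that the approximating distances are tight, and Contreras Hip and Zhuang [CZ] established the basic properties of the subsequential limits.

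When $d\ge3$ one can also measure hypersurfaces. Problem 7.11 of [DGZ] asks whether this geometry has minimal surfaces and, if so, what they look like. Multiplicative chaos on a fixed smooth hypersurface does not answer the question, because a minimizing surface adapts to the field at every scale.

In this paper we construct the area functional and its minimal hypersurfaces for every $d\ge3$ and all small $\xi$. We prove both tightness and uniqueness of the limit, which are the analogs for hypersurfaces of [DDDF] and [GM].

### 1.1 Definitions and main results

Fix $d\ge3$ and a smooth, radial, compactly supported kernel $\mathfrak K\ge0$ with $\int\mathfrak K^2=1$. After dilating space, we may assume that it is supported in the unit ball. Let $W$ be a white noise on $\mathbb R^d\times(0,1)$. For real $0\le m\le n$, set
$$h_{m,n}(x)=\int_{\mathbb R^d}\int_{2^{-n}}^{2^{-m}}\mathfrak K\Big(\frac{y-x}t\Big)t^{-\frac{d+1}2}\,W(dy,dt),\qquad h_n=h_{0,n},\qquad h=h_{0,\infty}.$$
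We put $h_{m,n}=0$ when $n\le m$. The distance function of $e^{2\xi h_n}|dx|^2$ is the metric studied in [DGZ]. Its hypersurface area element is
$$e^{\zeta h_n}\,d\mathcal H^{d-1},\qquad \zeta:=(d-1)\xi .$$

Borel sets are considered up to Lebesgue-null sets. We write $\partial^eE$ for the set of points at which $E$ has neither density $0$ nor density $1$. We write $\partial E$ for the set of points in no neighborhood of which $1_E$ is a.e. constant. Define
$$\mathrm{Area}_n(E)=\int_{\partial^eE}e^{\zeta h_n}\,d\mathcal H^{d-1}.$$

Let $\Gamma\neq\emptyset$ be the boundary of a compact smooth hypersurface $\Sigma_0$, for example a knot in $\mathbb R^3$. The *surfaces spanning* $\Gamma$ are the sets $\Sigma_E=\Sigma_0\,\Delta\,\partial^eE$, where $E$ is bounded and has finite perimeter. These are the usual competitors in the Plateau problem modulo $2$, and their topology is unrestricted. We will see that a.s. one of them minimizes $\int_{\Sigma_E}e^{\zeta h_n}d\mathcal H^{d-1}$. Choose a minimizer $\Sigma_n$ measurably, and let $S_n$ be the support of its area measure.

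**Theorem 1.1.** *There exists $\xi_0=\xi_0(d,\mathfrak K)>0$ such that for each $\xi\in(0,\xi_0)$ there are deterministic constants $\lambda_n>0$ with the following property. For every $\Gamma$, the pair*
$$\big(S_n,\ \lambda_n^{-1}e^{\zeta h_n}\mathcal H^{d-1}|_{\Sigma_n}\big)$$
*converges in probability as $n\to\infty$, for the Hausdorff distance and the weak topology. The limit $(S,\mu)$ is determined by $h$, and $S=\operatorname{supp}\mu\supset\Gamma$.*

The limit solves a variational problem for the following functional.

**Theorem 1.2.** *For $\xi\in(0,\xi_0)$, there is a random function $E\mapsto\mathbf A_h(E)\in[0,\infty]$ on bounded Borel sets with the following properties. When $\mathbf A_h(E)$ is finite, it is the total mass of a measure $\mathbf A_h(E;\cdot)$.*

1. *(Γ-convergence.) Fix $R,M,\varepsilon>0$. With probability tending to one, the following holds for all $E\subset B(0,R)$.*
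   - *If $\lambda_n^{-1}\mathrm{Area}_n(E)\le M$, some $E'$ satisfies $|E\Delta E'|<\varepsilon$ and $\mathbf A_h(E')\le\lambda_n^{-1}\mathrm{Area}_n(E)+\varepsilon$.*
   - *If $\mathbf A_h(E)\le M$, some $E'\subset B(0,R+1)$ satisfies $|E\Delta E'|<\varepsilon$ and $\lambda_n^{-1}\mathrm{Area}_n(E')\le\mathbf A_h(E)+\varepsilon$.*
2. *(Non-degeneracy.) A.s., sets of finite area are $L^1$-dense, the subsets of a ball with area at most $M$ form an $L^1$-compact family, and $\operatorname{supp}\mathbf A_h(E;\cdot)=\partial E$.*
3. *(Locality.) For open $U$, the restriction of $\mathbf A_h(E;\cdot)$ to $U$ is determined by $E\cap U$ and $h|_U$.*
4. *(Weyl scaling.) Let $f_n$ be continuous with $f_n\to f$ locally uniformly. Replacing $h_n$ by $h_n+f_n$ changes the limit to $e^{\zeta f}\mathbf A_h(E;\cdot)$.*
5. *(Symmetries.) The law of $\mathbf A_h$ is invariant under isometries. There is $\widehat Q\in\mathbb R$ such that, for $s\geq0$, we have $\lambda_{n+s}/\lambda_n\to2^{-(d-1-\zeta\widehat Q)s}$, and $E\mapsto\int e^{-\zeta h_s}d\mathbf A_h(2^{-s}E;\cdot)$ has the law of $2^{-\zeta\widehat Qs}\mathbf A_h$.*
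6. *(Plateau problem.) For each $\Gamma$, a.s. there is a spanning surface of least $\mathbf A_h$-area. Every such surface has area measure $\mu$, and hence support $S$.*

Away from $\Gamma$, a spanning surface is locally the boundary of a set. Its $\mathbf A_h$-area is therefore defined by locality; see Subsection 6.2.

**Theorem 1.3.** *For $\xi\in(0,\xi_0)$, there is $c(\xi)>0$ such that for each $\Gamma$, a.s. every open set $U$ meeting $S$ satisfies*
$$d-1+c(\xi)\le\dim_{\mathcal H}(S\cap U)\le d-\tfrac12 .$$

**Remark 1.4.** The results of [DGZ] cover the whole subcritical phase of the metric, whereas our $\xi_0$ is small. We treat only codimension one, and we construct the area from the field and not from the limiting distance function. See Section 8.

### 1.2 Related models

For $d=2$, minimal hypersurfaces are geodesics, and the corresponding theory is that of the LQG metric.

For i.i.d. weights on $\mathbb Z^d$, minimal surfaces were studied by Kesten [Kes]. Their macroscopic behavior is governed by a deterministic surface tension [RT, CT]. Fluctuation exponents for graph-like minimal surfaces in random environments, including strongly correlated ones, are studied in [DEHP, DEP]. In our model the limiting functional is random, and the surfaces are not assumed to be graphs.

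The closest work in method is that of Armstrong, Bou-Rabee and Kuusi [ABK]. They use quantitative homogenization to obtain a scaling limit for diffusion in a log-correlated potential. Our tightness proof follows the same general idea. As in [AK, AKL], it depends on how the homogenization scale grows with the contrast of the medium. Those works concern linear equations, and we prove the estimate needed for area directly.

### 1.3 Outline

#### 1.3.1 Comparison to the case of distances

The argument of [DGZ] uses the triangle inequality to compare all relevant lengths with a point-to-point distance. For hypersurfaces there are two basic quantities: the least area needed to *enclose* a ball, and the least area needed to *bisect* its volume. A priori the second could be much smaller, because a bisecting surface may be a foam with no large ball on either side. We compare the two by homogenization.

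For uniqueness, we compare two subsequential limits and show that the optimal constants in the comparison coincide, as in [GM, DG2]. In those papers the field is changed so that a geodesic is forced through a shortcut. We instead remove a band of scales from the field in a small region. In such a *window*, both limits look like multiples of Euclidean area, so they are nearly proportional.

#### 1.3.2 Detailed outline

Section 2 proves a gluing lemma and density estimates, assuming bounds for enclosing and bisecting areas. Section 3 shows that a weight with a short range of dependence homogenizes at a scale polynomial in these bounds. Section 4 deduces bounds which are uniform in $n$, by induction.

Section 5 shows that minimizers have a positive fraction of their area in windows. It follows that any two subsequential limits are proportional. Section 6 proves Theorems 1.1 and 1.2, and Section 7 proves Theorem 1.3.

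## 2 Preliminaries

### 2.1 Basic notation

Balls $B=B(x,r)$ are open and Euclidean, and $aB=B(x,ar)$. The $r$-neighborhood of $U$ is denoted by $U^r$. Constants $c,C$ depend only on $d$ and $\mathfrak K$ unless indicated otherwise. We always assume $\zeta\le1$.

A *weight* is a positive continuous function $w$. For $\psi\geq0$, we write
$$\mathcal A_w(u;\psi)=\int\psi w\,d|Du|,\qquad \mathcal A_w(u;U)=\mathcal A_w(u;1_U),\qquad \mathcal A_w(u)=\mathcal A_w(u;1).$$
Sets are identified with their indicators. We use the coarea formula, the identity $|D1_E|=\mathcal H^{d-1}|_{\partial^eE}$, and Federer's criterion that $E$ has finite perimeter if $\mathcal H^{d-1}(\partial^eE)<\infty$; see [AFP, Fed]. If $O$ contains an open set $U$, then
$$\partial^e(E\cup O)\cup\partial^e(E\setminus O)\subset(\partial^eE\setminus U)\cup\partial^eO. \tag{2.1}$$

### 2.2 Estimates for the field

The field $h_{m,n}$ is smooth, stationary and isotropic. Its value at $x$ depends only on the noise within distance $2^{-m}$ of $x$. Moreover, $h_{m,n}(2^{-m}\cdot)$ has the law of $h_{n-m}$.

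**Lemma 2.1.** *Let $g$ be $h_{m,n}$, or the field obtained from it by restricting the noise to a Borel set. Put $l=n-m+1$ and take suprema over $B(0,R2^{-m})$. Then for $u\geq0$,*
$$\mathbb P[\sup|g|>Cl+u]\le C_Re^{-u^2/(Cl)},\qquad \mathbb P[2^{-n}\sup|\nabla g|>C\sqrt l+u]\le C_Re^{-u^2/C}.$$

*Proof.* For $h_{m,n}$ with $n-m$ an integer, this follows from [DGZ, Lemma 2.3], scaling and a union bound. Restricting the noise stochastically decreases both suprema, by Anderson's inequality. ∎

Shifting $W$ by $\varphi\in L^2$ adds to $h$ the function
$$\mathcal K\varphi(x)=\iint\mathfrak K\Big(\frac{y-x}t\Big)t^{-\frac{d+1}2}\varphi(y,t)\,dy\,dt .$$
For bounded, compactly supported $b$ and a suitable constant $c$, take
$$\varphi(y,t)=c\,t^{-\frac{d+1}2}b(y)1_{[t_0,2t_0]}(t).\tag{2.2}$$
Then $\mathcal K\varphi$ is the convolution of $b$ with a smooth probability density supported in $B(0,2t_0)$, and $\|\varphi\|_2^2\asymp t_0^{-d}\|b\|_2^2$.

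### 2.3 Regular weights

Fix $\delta\in(0,1/4]$. A ball $B$ is *balanced* for $E$ if $|E\cap B|=|B|/2$.

**Definition 2.2.** Let
$$H_w(B)=\inf\{\mathcal A_w(O):B\subset O\subset2B\},\qquad I_w(B)=\inf\{\mathcal A_w(E;B):B\text{ is balanced for }E\},$$
$$X_\varrho(w;U)=\sup_{x\in U,\ r\le\varrho}\max\Big\{\frac{H_w(B(x,r))}{r^{d-1-\delta}},\ \frac{r^{d-1+\delta}}{I_w(B(x,r))}\Big\},\qquad X=X_1 .$$
An *enclosure* of $B$ is a set $O$ with $B\subset O\subset2B$ and $\mathcal A_w(O)\le2H_w(B)$.

By scaling, and by sliding a ball out of an enclosure until it is balanced, we have
$$X_r(w;rU)=r^\delta X(w(r\cdot);U),\qquad H_w(B(x,r))\ge\inf_{|y-x|\le3r}I_w(B(y,r)).\tag{2.3}$$
In the rest of this section we omit $w$ from the notation and take $\Lambda\geq1$. The first two lemmas use the covering argument behind Gustin's boxing inequality [Gus].

**Lemma 2.3.** *If $|y|\le r\le1$ and $X_r(w;U^{2r})\le\Lambda$, then*
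$$\int_U|u(x+y)-u(x)|\,dx\le C\Lambda r^{1-\delta}\mathcal A(u;U^{2r}).$$

*Proof.* By the coarea formula we may take $u=1_E$. Suppose that $E$ has density $1$ at one of $x,x+y$ and density $0$ at the other. Grow a ball at $x$ to radius $r$, slide it to $x+y$, and shrink it. At some moment it is balanced, and its closure contains $x$ or $x+y$.

Vitali's lemma gives disjoint balanced balls $B_i$, of radii $r_i\le r$, whose fivefold dilates cover all the balls so obtained. The integral is then at most
$$C\sum r_i^d\le C\Lambda r^{1-\delta}\sum\mathcal A(E;B_i).\qquad∎$$

In particular, bounds on area and on $X$ give local compactness in $L^1$.

**Lemma 2.4 (Gluing).** *Let $U$ be bounded and open, and let $\chi$ be $[0,1]$-valued and $\tau^{-1}$-Lipschitz. Put $T=U\cap\{0<\chi<1\}$. Suppose $r\le1/5$ and $X_{5r}(w;T)\le\Lambda$. For bounded $u,v\in BV(U^{20r})$, there is a function $z$ on $U$ such that:*

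- *$z$ lies between $u$ and $v$;*
- *$z=v$ on $\{\chi=0\}$, and $z=u$ on $\{\chi=1\}\setminus T^{10r}$;*
- *for every Borel $\psi:U\to[0,1]$,*
$$\mathcal A(z;\psi)\le\mathcal A(u;\psi\chi)+\mathcal A(v;\psi(1-\chi))+\frac{C\Lambda^2}\tau\Big(r^{1-2\delta}\big[\mathcal A(u;T^{20r})+\mathcal A(v;T^{20r})\big]+r^{-\delta}\|u-v\|_{L^1(T^{20r})}\Big).$$

*Proof.* It suffices to treat $u=1_E$ and $v=1_{E'}$. In general, we glue $\{u>t\}$ to $\{v>t\}$ and integrate over $t$.

Let $D=E\Delta E'$. At each density point $x\in T$ of $D$, take $B(x,r)$ if $D$ fills at least half of it. Otherwise take a smaller concentric ball which is balanced for $D$. Select disjoint balls $B_i$ among these, of radii $r_i$, such that the $5B_i$ cover these density points. Let $O_i$ be an enclosure of $5B_i$.

For a.e. $s\in(0,1)$, the slice $U\cap\{\chi=s\}$ has finite area. So finitely many of the $5B_i$ which meet the slice cover the density points of $D$ on it, up to an arbitrarily small area. We absorb this area into the error term. Let $O^s$ be the union of the corresponding $O_i$, and set
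$$Z=\{\chi>s\}\setminus O^s,\qquad E^s=(E\cap Z)\cup(E'\setminus Z).$$
At a point outside $\partial^eO^s$, the set $O^s$ has density $0$ or $1$. Considering these two cases shows that in $U$, apart from the uncovered part of the slice,
$$\partial^eE^s\subset(\partial^eE\cap\{\chi\ge s\})\cup(\partial^eE'\cap\{\chi\le s\})\cup(\partial^eE'\cap\overline{O^s})\cup\partial^eO^s .$$

Take $z=\int_0^11_{E^s}ds$. The first two sets give the main terms. A given point belongs to $\overline{O^s}$ for a set of $s$ of measure at most $Cr/\tau$, which handles the third set. The fourth contributes at most $C\Lambda\tau^{-1}\sum r_i^{d-\delta}$. For a balanced ball, $r_i^{d-\delta}\le\Lambda r^{1-2\delta}\mathcal A(D;B_i)$. For the other balls, $r_i^{d-\delta}\le Cr^{-\delta}|D\cap B_i|$. ∎

When $u,v$ are sets and $\psi$ is given, we may take $z$ to be one of the sets $E^s$. The proof is local and the balls depend only on $E\Delta E'$. It therefore also applies to spanning surfaces $\Sigma_E,\Sigma_{E'}$ away from $\Gamma$.

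Call $E$ *$K$-minimal* in $U$ if $\mathcal A(E;U)\le\mathcal A(E';U)+K|E\Delta E'|$ whenever $E\Delta E'\Subset U$. By the coarea formula, $[0,1]$-valued competitors are then allowed as well. By (2.1), for a ball $B\subset O\Subset U$,
$$\mathcal A(E;B)\le\mathcal A(O)+K|O|.\tag{2.4}$$

**Lemma 2.5.** *There is $C_1=C_1(d)\geq1$ with the following property. Suppose $E$ is $1$-minimal in $B(x,1)$, $x\in\partial E$, and $X(w;B(x,1))\le\Lambda$. Then $\mathcal A(E;B(x,\frac14))$, $|B(x,\frac14)\cap E|$ and $|B(x,\frac14)\setminus E|$ are all at least $c\Lambda^{-C_1}$.*

*Proof.* We use De Giorgi's iteration. Let $m(s)=\mathcal A(E;B(x,s))$, let $0<\tau<s\le1/8$, and put $r=(2\Lambda m(s))^{1/d}$.

Suppose first that $r\le\tau/100$. No ball of radius $r$ in $B(x,s)$ is balanced. After complementing $E$ if necessary, it fills less than half of each such ball. Every density point of $E$ in $B(x,s-r)$ is then the center of a smaller balanced ball, so
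$$|E\cap B(x,s-r)|\le C\Lambda r^{1-\delta}m(s).$$
Glue $\emptyset$ to $E$ with a cutoff equal to $1$ on $B(x,s-\tau)$ and to $0$ outside $B(x,s-\tau/2)$. Minimality gives
$$m(s-\tau)\le C\Lambda^3\tau^{-1}r^{1/2}m(s)\le C\Lambda^4\tau^{-1}m(s)^{1+\frac1{2d}}.$$
This bound is trivial if $r>\tau/100$.

Iterate with geometrically decreasing $\tau$. If $m(1/8)\le c\Lambda^{-8d}$, we obtain $m(1/16)=0$, which contradicts $x\in\partial E$. This proves the area bound.

By (2.4), $m(1/4)\le C\Lambda$. Gluing $\emptyset$ to $E$ once more gives, for every small $r$,
$$m(1/8)\le C\Lambda^2\big(\Lambda r^{1/2}+r^{-1}|E\cap B(x,\tfrac14)|\big).$$
Taking $r=c\Lambda^{-C}$ proves the volume bound for $E$. The complement is treated in the same way. ∎

## 3 Homogenization of the fine field

In this section, we show that a regular weight with a short range of dependence behaves like a constant weight. From now on,
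$$N=1000d\qquad\text{and}\qquad\delta\le1/N .$$
Let $\psi_{x,s}(y)=(s-|y-x|)_+$. Write $u_\eta$ for the convolution of $u$ with a standard mollifier supported in $B(0,\eta)$.

**Definition 3.1.** Let $\eta=\varepsilon^{20}$. A weight $w$ is *$(\varepsilon,\kappa)$-homogeneous* if $X_{1/2}(w;B(0,20))\le1/\varepsilon$ and the following hold for every Borel $u:\mathbb R^d\to[0,1]$.

- **(L)** For $|x|\le4$ and $s\le2$,
$$\kappa\int\psi_{x,s-4\eta}|\nabla u_\eta|\le\mathcal A_w(u;\psi_{x,s})+\varepsilon^{10}.$$
- **(U)** There is $v:B(0,7)\to[0,1]$ with $\|v-u_\eta\|_{L^1(B(0,7))}\le\eta$ such that, for all $1$-Lipschitz $\psi\ge0$ vanishing outside $B(0,7)$,
$$\mathcal A_w(v;\psi)\le\kappa\int\psi|\nabla u_\eta|+\varepsilon^{10}.$$

**Proposition 3.2.** *Let $\varepsilon$ be sufficiently small, let $2^{-k}=\varepsilon^N$, and let $w$ be a constant multiple of $e^{\zeta h_{k,n}}$. Suppose*
$$p:=\mathbb P[X_{1/2}(w;B(0,20))>1/\varepsilon]\le\varepsilon^N .$$
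*Then there is a deterministic $\kappa\in[c\varepsilon,C\varepsilon^{-2}]$ such that $w$ is $(\varepsilon,\kappa)$-homogeneous on an event of probability at least $1-p-e^{-1/\varepsilon}$. This event is determined by $w|_{B(0,22)}$. On it, for $|x|\le1$ and $\varepsilon^{1/d}\le r\le1$,*
$$c\kappa r^{d-1}\le H_w(B(x,r))\le C\kappa r^{d-1},\qquad I_w(B(x,r))\ge c\kappa r^{d-1}.\tag{3.1}$$

The proof uses concentration and a union bound over coarse profiles to replace a penalized area by its expectation. A similar balance between entropy and concentration appears in [RT]. The expectation is convex and invariant under isometries, so it can be evaluated by mollification.

*Proof.* Set
$$L=\varepsilon^{-N},\qquad \ell=\varepsilon^{140},\qquad\tau=\varepsilon^{180},\qquad K=\varepsilon^{-220},\qquad\varrho=\varepsilon^{240}.$$
Note that $r^{-\delta}\le1/\varepsilon$ for $r\ge1/L$. Let $\mathcal Y$ be the event $\{X_{1/2}(w;B(0,20))\le1/\varepsilon\}$, and write $B_\ell=B(0,\ell)$. Define
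$$V(f;\psi)=\inf_u\Big\{\mathcal A_w(u;\psi)+K\int\psi|u-f|\Big\},\qquad \kappa=\frac{\mathbb EV(y\mapsto y_1;B_\ell)}{|B_\ell|}.$$
The function $V$ is convex in $f$, and monotone and superadditive in $\psi$. By stationarity and isotropy, an affine function $f$ satisfies $\mathbb EV(f;B(z,\ell))=\kappa|\nabla f||B_\ell|$.

*Step 1: A crude approximation.* Cover $B(0,10)$ by balls $B(x_i,\varrho)$ with bounded overlap, and choose enclosures $O_i$. For Lipschitz $f$, let $\tilde f(x)=\max\{f(x_i):x\in O_i\}$. This function jumps only across the $\partial^eO_i$, and by at most $4\varrho\operatorname{Lip}f$. On $\mathcal Y$, for $A\subset B(0,10)$, we thus have
$$|\tilde f-f|\le2\varrho\operatorname{Lip}f,\qquad\mathcal A_w(\tilde f;A)\le C\varepsilon^{-2}|A^{5\varrho}|\operatorname{Lip}f.\tag{3.2}$$
Using a constant competitor off $\mathcal Y$, we obtain $\kappa\le C\varepsilon^{-2}$.

*Step 2: Concentration.* Consider the following pairs $(f,\psi)$.

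- (a) The function $f$ vanishes outside $B(0,10)$, is constant on the cubes of a grid of mesh $\varepsilon^{300}$, and takes values in $\varepsilon^{300}\mathbb Z\cap[0,1]$. Also $\psi=\psi_{x,s}$, where $|x|\le5$ and $s\le2$ lie on a grid of mesh $\eta/(10d)$.
- (b) We have $f(y)=e\cdot y$, with $e$ in an $\varepsilon^{300}$-net of the sphere. Also $\psi=1_{B(z,\ell)}$, with $z\in(\tau/d)\mathbb Z^d\cap B(0,9)$.

There are at most $\exp(\varepsilon^{-301d})$ such pairs, and $V\le CK$ for each of them.

Split the relevant noise into $CL^d$ independent coordinates, according to spatial cubes of side $1/L$. Suppose two configurations in $\mathcal Y$ differ in $m$ coordinates. Their weights then agree outside $m$ balls of radius $C/L$. Take a competitor for the first configuration, truncated to the range of $f$. Make it constant on enclosures of these balls chosen for the second configuration. By (2.1) and symmetry, the two values of $V$ differ by at most $Cm\varepsilon^{-2}L^{1-d}$.

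In a product of $n_0$ probability spaces, two sets at Hamming distance at least $m$ have probabilities whose product is at most $e^{-m^2/n_0}$. This follows from the bounded differences inequality [McD]. Intersecting level sets of $V$ with $\mathcal Y$, we get
$$\mathbb P\big[\mathcal Y\cap\{|V-\operatorname{Med}V|>t\}\big]\le8\exp(-ct^2\varepsilon^4L^{d-2}).$$
Take $t=\varepsilon^{250d}$. Since $d\ge3$, this bound beats the number of pairs. It also gives $|\operatorname{Med}V-\mathbb EV|\le2t$. So, with probability at least $1-p-e^{-1/\varepsilon}$, the event $\mathcal Y$ holds and
$$|V(f;\psi)-\mathbb EV(f;\psi)|\le\varepsilon^{31}|B_\ell|\quad\text{for all pairs in (a) and (b)}.\tag{3.3}$$
We work on this event for the rest of the proof.

*Step 3: Proof of (L).* The left side of (L) is at most $C\varepsilon^{-22}$, so we may assume $\mathcal A_w(u;\psi_{x,s})\le\varepsilon^{-23}$. Then $\mathcal A_w(u;B(x,s-\eta/2))\le2\varepsilon^{-43}$.

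Average $u$ over grid cubes and round the values. By Lemma 2.3, this gives $f$ as in (a) with $\|u-f\|_{L^1(B(x,s-\eta))}\le C\varepsilon^{255}$. Choose a cone in (a) lying between $\psi_{x,s-2\eta}$ and $\psi_{x,s-\eta}$. By (3.3),
$$\mathcal A_w(u;\psi_{x,s})+C\varepsilon^{31}\ge\mathbb EV(f;\psi_{x,s-2\eta}).$$
Stationarity and Jensen's inequality, followed by superadditivity, give
$$\mathbb EV(f;\psi_{x,s-2\eta})\ge\mathbb EV(f_\eta;\psi_{x,s-3\eta})\ge\int\psi_{x,s-4\eta}(z)\frac{\mathbb EV(f_\eta;B(z,\ell))}{|B_\ell|}\,dz .$$
By Taylor expansion, the last ratio is at least $\kappa|\nabla f_\eta(z)|-CK\ell^2\eta^{-2}$, and $K\ell^2\eta^{-2}=\varepsilon^{20}$. Replacing $f_\eta$ by $u_\eta$ costs at most $C\kappa\eta^{-1}\varepsilon^{255}$. This proves (L).

*Step 4: Proof of (U).* Let $f=u_\eta$. For $z\in B(0,8)$, let $z'$ be a nearest point of the lattice in (b). By (3.3) and Taylor expansion, there is a $[0,1]$-valued function $v_{z'}$ with
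$$\mathcal A_w(v_{z'};B(z',\ell))+K\|v_{z'}-f\|_{L^1(B(z',\ell))}\le(\kappa|\nabla f(z)|+C\varepsilon^{11})|B_\ell|\le C\varepsilon^{-22}|B_\ell| .$$
Glue $v_{z'}$ to $\tilde f$ with $r=\varrho$, using a cutoff equal to $1$ on $B(z',\ell-3\tau)$ and to $0$ outside $B(z',\ell-2\tau)$. Call the result $\tilde v_z$.

By (3.2), the area of $\tilde f$ in the boundary layer is at most $C\varepsilon^{18}|B_\ell|$. The error term in Lemma 2.4 is at most $C\varepsilon^{15}|B_\ell|$. Hence
$$\mathcal A_w(\tilde v_z;B(z,\ell))\le(\kappa|\nabla f(z)|+C\varepsilon^{11})|B_\ell| .$$
Define $v(x)$ to be the average of $\tilde v_z(x)$ over $z\in B(x,\ell)$. Since $\tilde v_z-\tilde f$ has compact support in $B(z,\ell)$,
$$Dv=|B_\ell|^{-1}\int1_{B(z,\ell)}D\tilde v_z\,dz .$$
This gives the area bound in (U). The $L^1$ bound follows because $\tilde v_z$ lies between $v_{z'}$ and $\tilde f$.

*Step 5: Proof of (3.1).* Let $B=B(x,r)$ and apply (U) to the indicator of $1.5B$. Glue the resulting function to $1$ across $1.3B\setminus1.2B$, and to $0$ across $1.8B\setminus1.7B$. With radius $\eta$ in Lemma 2.4, the errors are at most $C\varepsilon^{10}$. The coarea formula then gives
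$$H_w(B)\le C\kappa r^{d-1}+C\varepsilon^{10}.$$
For $r=1/2$, (2.3) gives $H_w(B)\ge c\varepsilon$. So $\kappa\ge c\varepsilon$, and the additive error can be dropped.

Now let $|x|\le4$, and suppose that $B$ is balanced for $E$ with $\mathcal A_w(E;B)\le\kappa$. Put $u=1_E$ and $B'=(1-\frac1{10d})B$. The set $E$ fills between $0.4$ and $0.6$ of $B'$. Lemma 2.3 gives $\|u-u_\eta\|_{L^1(B')}\le C\varepsilon^{16}$, which is much smaller than $r^d$. The Euclidean Poincaré inequality therefore yields $\int_{B'}|\nabla u_\eta|\ge cr^{d-1}$.

By (L), $\mathcal A_w(E;B)\ge c\kappa r^{d-1}$. This proves the lower bound for $I_w$, and (2.3) gives the one for $H_w$. ∎

## 4 Bounds for enclosing and bisecting areas

In this section, we show that the weights are regular uniformly in $n$. We use the provisional normalization
$$a_n=\operatorname{Med}H_{e^{\zeta h_n}}(B(0,1)),\qquad w_n=a_n^{-1}e^{\zeta h_n},\qquad w_n^{[k]}=a_{n-k}^{-1}e^{\zeta h_{k,n}(2^{-k}\cdot)},$$
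where $h_n=0$ for $n\le0$. The weight $w_n^{[k]}$ has the law of $w_{n-k}$.

**Proposition 4.1.** *Let $\delta\le1/N$ and $q\ge4d/\delta$. There are $\zeta_0,M>0$ such that for $\zeta<\zeta_0$, all $n$, and all $t\ge M$,*
$$\mathbb P[X(w_n;B(0,1))>t]\le(M/t)^q .$$
*Moreover, $|\log(a_n/a_{n-s})|\le C_M(1+s)$ for $s\geq0$.*

*Proof.* Take $M$ large. The bound holds for $n\le0$, since the weight is then constant. We argue by induction on $\lceil n\rceil$.

Fix $t\ge M$, and put $\varepsilon=t^{-d}$, $2^{-j}=1/t$ and $2^{-k}=\varepsilon^N$. Let $\mathcal C$ be the event that
$$e^{\zeta|h_{s\wedge n}|}\le t^{\delta/20}\quad\text{on }B(0,30),\quad\text{for }s\in\{1,j,k\}.$$
Since $k=Nd\log_2t$, Lemma 2.1 gives $\mathbb P[\mathcal C^c]\le\varepsilon^q$ when $\zeta_0$ is small. This choice does not depend on $t$ or $n$.

*Step 1: Large balls.* Let $w=a_{n-1}^{-1}e^{\zeta h_{k,n}}$. On $\mathcal C$, it is within a factor $t^{\delta/10}$ of $w_n^{[1]}(2\cdot)$. By the induction hypothesis,
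$$\mathbb P[X_{1/2}(w;B(0,20))>1/\varepsilon]\le\varepsilon^q+C(Mt^{\delta/10}\varepsilon)^q\le\varepsilon^{q/2}\le\varepsilon^N .$$
So Proposition 3.2 applies. With probability at least $1-3\varepsilon^{q/2}>1/2$, both $\mathcal C$ and (3.1) hold.

It follows that $a_n$ is within a factor $Ct^{\delta/20}$ of $\kappa a_{n-1}$. By scaling, $a_{n-j}$ is the median of $t^{d-1}H_{e^{\zeta h_{j,n}}}(B(0,1/t))$. It is therefore within a factor $Ct^{\delta/10}$ of $\kappa a_{n-1}$. Thus
$$(a_n/a_{n-j})^{\pm1}\le Ct^{\delta/5}.\tag{4.1}$$
On the same event, balls of radius at least $1/t$ contribute at most $Ct^{\delta/10}\le t$ to $X(w_n;B(0,1))$.

*Step 2: Small balls.* On $\mathcal C$, (2.3) and (4.1) give
$$X_{1/t}(w_n;B(0,1))\le t^{-\delta/2}X(w_n^{[j]};B(0,t)).$$
By the induction hypothesis and a union bound, the right side exceeds $t$ with probability at most
$$Ct^{d-\delta q/2}(M/t)^q\le\tfrac12(M/t)^q .$$
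Also $3\varepsilon^{q/2}\le\frac12(M/t)^q$, so the induction closes.

Finally, (4.1) holds for all $n$ and all $j\ge\log_2M$. Taking quotients gives the last assertion for smaller $s$ too. ∎

We now fix
$$\theta=1/C_1,\qquad\delta=\min\{1/N,\theta/2\},\qquad q=\max\{4d/\delta,\,10dN/\theta\}.$$
We will decrease $\zeta_0$ twice more, by amounts depending only on $d$ and $\mathfrak K$.

## 5 Comparison between subsequential limits

In this section, we show that any two subsequential limits are proportional. To avoid boundary effects, we work on a torus $\mathbb T$ of integer side $T\ge100$. Its noise is the periodic extension of $W$ from the centered cube of side $T$. The local estimates above remain valid, and $X(w_n;\mathbb T)$ is tight.

### 5.1 Subsequential limits

For a Borel set $A$, a weight $\psi$ and $K>0$, let
$$V_n(A,\psi,K)=\min_E\{\mathcal A_{w_n}(E;\psi)+K|E\Delta A|\}.\tag{5.1}$$
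By the coarea formula, allowing $[0,1]$-valued competitors does not change the minimum. Throughout this section, $E$ denotes a measurably chosen minimizer, and $\mu=\psi w_n|D1_E|$. Note that $\mu(\mathbb T)\le V_n\le K|\mathbb T|$.

The functions $V_n$ are locally equi-Lipschitz in $(1_A,\log\psi,\log K)\in L^1\times C(\mathbb T)\times\mathbb R$. They therefore have subsequential limits $V$ in law, uniformly on compact sets of parameters. Set
$$F(A,\psi)=\sup_KV(A,\psi,K).$$
Use a Skorokhod coupling in which $X(w_n;\mathbb T)$ also converges. Then $F(\cdot,\psi)$ is the Γ-limit of $\mathcal A_{w_n}(\cdot;\psi)$, by the usual characterization through Moreau–Yosida approximations [DM]. That is, $F(A,\psi)\le\liminf\mathcal A_{w_n}(A_n;\psi)$ whenever $A_n\to A$, and some *recovery sequence* $A_n\to A$ has areas converging to $F(A,\psi)$.

By Lemma 2.3, sequences of bounded area are precompact. Hence
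$$V(A,\psi,K)=\min_{A'}\{F(A',\psi)+K|A'\Delta A|\}.\tag{5.2}$$
The same lemma shows that $F$ has compact sublevel sets and is positive except at $\emptyset$ and $\mathbb T$. Taking limits of finite unions of enclosures shows that $F$ is finite on a dense family of sets.

**Proposition 5.1.** *Suppose $(V_n,V_{n'})\to(V,V')$ in law along a sequence with $n,n'\to\infty$. Then there is a deterministic $\rho\in(0,\infty)$ such that a.s. $F'=\rho F$.*

We fix such a sequence, and mark objects associated with $n'$ by primes. Let
$$\mathcal X_\Lambda=\{X(w_n;\mathbb T)\vee X(w_{n'};\mathbb T)\le\Lambda\}.$$

### 5.2 Good scales

Let $R_0=100d$ and $\mathcal I_m=10\mathbb N\cap[m,2m]$. For a dyadic cube $Q$ of side $r=2^{-k}$ and center $z_Q$, define the shell
$$\mathbb S_Q=\{R_0r\le|y-z_Q|\le10R_0r\}.$$
An event $\mathcal G_Q$ is *local* if it is determined by the noise over $\{R_0r/2<|y-z_Q|<11R_0r\}$. Given such events and a constant $\Lambda_1$, call $Q$ *good* if $\mathcal G_Q$ occurs and $|\nabla h_k|\le\Lambda_1/r$ on $B(z_Q,11R_0r)$. Let $Q_k(x)$ be the cube of side $2^{-k}$ containing $x$.

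**Lemma 5.2.** *There are $p_0,\Lambda_1>0$ such that the following holds whenever the $\mathcal G_Q$ are local and have probability at least $1-p_0$. With probability at least $1-C_Te^{-m}$, for every $x\in\mathbb T$, the cube $Q_k(x)$ is good for at least nine tenths of the $k\in\mathcal I_m$. The same holds on bounded subsets of $\mathbb R^d$.*

*Proof.* There are $C_T2^{2dm}$ nested chains of cubes. Along a chain, the events with $k\in\mathcal I_m$ depend on disjoint parts of the noise. For small $p_0$, a union bound shows that at most one twentieth of them fail on any chain, with the required probability.

Let $Y_j=2^{-j}\sup|\nabla h_{j-1,j}|$, where the supremum is over $B(z_{Q_j(x)},12R_02^{-j})$. These variables are independent and have uniformly Gaussian tails. Another union bound gives $\sum_{j\le2m}Y_j\le Cm$ on all chains. On the ball in the definition of a good cube, $2^{-k}|\nabla h_k|\le\sum_{j\le k}2^{j-k}Y_j$. For large $\Lambda_1$, this exceeds $\Lambda_1$ for at most one twentieth of the $k\in\mathcal I_m$. ∎

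We always include in $\mathcal G_Q$ the condition
$$X(w_n^{[k]};2^k\mathbb S_Q)\vee X(w_{n'}^{[k]};2^k\mathbb S_Q)\le\Lambda_0,\tag{5.3}$$
where $\Lambda_0$ is chosen so that this has probability at least $1-p_0/2$. The natural unit of area near $Q$ is
$$g_Q=r^{d-1}\psi(z_Q)e^{\zeta h_k(z_Q)}a_{n-k}/a_n .$$

**Lemma 5.3.** *Let $k$ be large, depending on $\psi,K,\Lambda$. On $\mathcal X_\Lambda$, every good cube $Q$ of side $r=2^{-k}$ has the following properties.*

1. *There is a set $O_Q$ with $B(z_Q,9R_0r)\subset O_Q\subset B(z_Q,10R_0r)$ and $\mathcal A_{w_n}(O_Q;\psi)\le Cg_Q$. Also $g_Q\ge c_\psi\Lambda^{-1}r^{d-1+\delta}$ and $\mu(Q)\le Cg_Q$.*
2. *If $Q$ meets $\partial E$, there is $x_Q\in\partial E$ with $|x_Q-z_Q|=2R_0r$ and $\mu(B(x_Q,r/4))\ge cg_Q$.*

*Proof.* Rescale space by $1/r$ and area by $1/g_Q$. Near the shell, the weight $\psi w_n$ is then within a constant factor of $w_n^{[k]}$.

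To obtain $O_Q$, add to $B(z_Q,9R_0r)$ enclosures of boundedly many balls of radius $r$ which cover its boundary. The lower bound on $g_Q$ follows from (2.3). It implies $Kr^d\le g_Q$ for large $k$, so (2.4) gives the bound on $\mu(Q)$.

Suppose that $\partial E$ meets $Q$ but misses the sphere of radius $2R_0r$. After complementing if necessary, $E$ is empty near this sphere. Let $D$ be the part of $E$ inside it, so that $|D|>0$. Minimality gives $\mathcal A_{w_n}(D;\psi)\le K|D|$. Lemma 2.3, with $|y|=5R_0r$, gives $|D|\le C\Lambda r^{1-\delta}\mathcal A_{w_n}(D)$. These are incompatible for large $k$.

Hence $x_Q$ exists, and Lemma 2.5 gives the lower bound on the area near it. ∎

### 5.3 Comparison up to constants

The next lemma chooses scales according to the ratio of the two normalizations, in the spirit of [DG1].

**Lemma 5.4.** *There are deterministic constants $0<c\le C<\infty$, depending on the sequence, such that a.s. $cF\le F'\le CF$.*

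*Proof.* The ratio $g'_Q/g_Q$ is deterministic and depends only on $k,n,n'$. By Proposition 4.1, we may pass to a subsequence along which it converges to some $\gamma_k\in(0,\infty)$ for every $k$. Let $\bar\gamma_m$ be a median of $(\gamma_k)_{k\in\mathcal I_m}$, and let $\rho>\bar\gamma_m$.

Work on $\mathcal X_\Lambda$ and on the event of Lemma 5.2. Every point of $\partial E$ lies in a good cube with $k\in\mathcal I_m$ and $g'_Q\le\rho g_Q$. Choose such cubes so that the balls $B(z_Q,3R_0r)$ are disjoint and their triples cover $\partial E$. Lemma 5.3 gives $\sum g_Q\le C\mu(\mathbb T)$.

Let $E'=E\cup\bigcup O'_Q$. By (2.1) and Lemma 5.3,
$$\mathcal A_{w_{n'}}(E';\psi)\le C\rho\,\mu(\mathbb T),\qquad|E\Delta E'|\le C_\psi\Lambda2^{-m/2}\mu(\mathbb T).$$

Suppose that $\bar\gamma_m\to\gamma<\infty$ along a subsequence. Send $n,n'$, then $m$, then $\Lambda$ to infinity. For every $\rho>\gamma$, we obtain
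$$V'(A,\psi,C\rho K)\le C\rho V(A,\psi,K)\quad\text{a.s.}$$
By continuity, this holds for all parameters simultaneously. Hence $F'\le C\gamma F$.

Non-degeneracy excludes $\gamma=0$. Exchanging $n$ and $n'$ excludes the limit point $\gamma=\infty$ and gives the opposite inequality. ∎

Let $c_*$ and $C_*$ be the optimal constants in Lemma 5.4. We assume for contradiction that $c_*<C_*$, and choose a small $\beta>0$ with
$$(1-2\beta)C_*\ge\sqrt{c_*C_*}.\tag{5.4}$$
By (5.2), uniformly on compact sets of parameters,
$$V_{n'}(A,\psi,C_*K)\le C_*V_n(A,\psi,K)+o_{\mathbb P}(1),\tag{5.5}$$
where $o_{\mathbb P}(1)\to0$ in probability as $n,n'\to\infty$.

### 5.4 Improving the comparison in windows

Let $J$ be a large even integer, and define $\varepsilon$ by $\varepsilon^N=2^{-J/2}$. Given $k$, let $s=2^{-k-3J/2}$. For a *site* $y\in\frac s{2d}\mathbb Z^d$, put
$$\omega_y=a_{n-k-3J/2}^{-1}\,e^{\zeta h_{k+2J,n}(y+s\cdot)}.$$
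Locally, this has the law of $e^{-\zeta h_{J/2}}w_{n-k-3J/2}$. For small $\zeta_0$, Lemma 2.1 and Proposition 4.1 give
$$\mathbb P[X(\omega_y;B(0,20))>\varepsilon^{-\theta}]\le C\varepsilon^{5dN}.$$
So Proposition 3.2 provides constants $\kappa,\kappa'$ for $\omega_y,\omega'_y$. They do not depend on $y$.

Call $y$ *regular* if both weights satisfy $X(\cdot\,;B(0,20))\le\varepsilon^{-\theta}$ and the event of Proposition 3.2. This fails with probability at most $C2^{-5dJ/2}$. Call $y$ a *window* if it is regular and the oscillation of $h_{k+2J}$ on $B(y,30s)$ is at most $2^{-J/4}$. Define
$$\mathcal W_k=\bigcup_{y\text{ a window}}B(y,s/4),\qquad\rho_k=\frac{\kappa'a_{n'-k-3J/2}/a_{n'}}{\kappa\,a_{n-k-3J/2}/a_n}.$$
The number $\rho_k$ is deterministic.

**Lemma 5.5.** *Let $J$ be large, depending on $\beta$. Let $k$ be large, depending on $J,\psi,K,\Lambda$. If $\rho_k\le(1-2\beta)C_*$, then on $\mathcal X_\Lambda$,*
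$$C_*V_n(A,\psi,K)-V_{n'}(A,\psi,C_*K)\ge c\beta C_*\,\mu(\mathcal W_k)-o_{\mathbb P}(1).$$

*Proof.* Choose windows $y_j$ such that the balls $B(y_j,30s)$ are disjoint, each $B(y_j,s/4)$ meets $\partial E$, and $\sum_j\mu(B(y_j,s/4))\ge c\mu(\mathcal W_k)$. Put
$$\chi_j=(1-|\cdot-y_j|/s)_+,\qquad\tilde\chi_j=1\wedge(3-|\cdot-y_j|/s)_+,\qquad m_j=\int\chi_j\,d\mu .$$

*Step 1: A competitor in one window.* Let
$$b_j=s^{d-1}\psi(y_j)e^{\zeta h_{k+2J}(y_j)}a_{n-k-3J/2}/a_n,$$
so that $b_j'\kappa'=\rho_kb_j\kappa$. Rescale $B(y_j,s)$ to the unit ball and write $\omega=\omega_{y_j}$. Areas for $\psi w_n$ then equal $b_j$ times areas for $\omega$, up to a factor $1\pm\beta/10$. The same holds with primes.

As in Lemma 5.3, $Ks^d/b_j\to0$ uniformly as $k\to\infty$. Lemma 2.5, the choice $\theta=1/C_1$ and (2.4) give
$$\mathcal A_\omega(E;\chi_j)\ge c\varepsilon,\qquad\mathcal A_\omega(E;B(0,3))\le C/\varepsilon.\tag{5.6}$$
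Apply (L) for $\omega$, and (U) for $\omega'$, to $u=1_E$. Recall that $\kappa'/\kappa$ lies between $c\varepsilon^3$ and $C\varepsilon^{-3}$. Using also Lemma 2.3, we obtain $v_j$ with
$$\mathcal A_{\omega'}(v_j;\chi_j)\le(1+C\varepsilon^6)\frac{\kappa'}\kappa\mathcal A_\omega(E;\chi_j),$$
$$\mathcal A_{\omega'}(v_j;B(0,\tfrac32))\le C\varepsilon^{-4},\qquad\|v_j-1_E\|_{L^1(B(0,2))}\le C\varepsilon^{17}.$$

*Step 2: A competitor elsewhere.* Let $\phi=1-\frac12\sum\chi_j+\varepsilon^{16}\sum\tilde\chi_j$. Let $v_0$ be a minimizer for $V_{n'}(E,\psi\phi,K')$, where $K'$ is a large deterministic constant. On $\mathcal X_\Lambda$, the set $E$ lies in a fixed compact family, and there are finitely many possibilities for $\phi$. So (5.5) gives
$$\mathcal A_{w_{n'}}(v_0;\psi\phi)+K'\|v_0-1_E\|_1\le C_*\int\phi\,d\mu+o_{\mathbb P}(1).\tag{5.7}$$

*Step 3: Gluing.* Glue each $v_j$ to $v_0$ with cutoff $\chi_j$, using radius $\varepsilon^{20}$ in rescaled coordinates. In these coordinates, the error in Lemma 2.4 is at most
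$$C\varepsilon^{13}+C\varepsilon^{17}\mathcal A_{\omega'}(v_0;B(0,2))+C\varepsilon^{-3}\|v_0-1_E\|_{L^1(B(0,2))}.$$
The first term is negligible compared with $\frac{\kappa'}\kappa\mathcal A_\omega(E;\chi_j)\ge c\varepsilon^4$. The second is covered by the last summand in $\phi$. The third is covered by $K'$, because $b_j'$ is bounded on $\mathcal X_\Lambda$.

Let $z$ be the average of $v_0$ and the glued function. By (5.6) and (5.7), for large $k$,
$$\mathcal A_{w_{n'}}(z;\psi)+C_*K\|z-1_E\|_1\le C_*\mu(\mathbb T)-\tfrac12\Big[C_*(1-C\varepsilon^{14})-(1+\tfrac\beta2)\rho_k\Big]\sum_jm_j+o_{\mathbb P}(1).$$
Here we used $Ks^d\le\varepsilon^{14}m_j$ to bound the volume term inside the windows. The bracket is at least $\beta C_*$. Using $z$ as a competitor in (5.1) proves the lemma. ∎

### 5.5 Minimizers pass through windows

Let $Y$ be a $[0,1]$-valued Lipschitz function of the three variables
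$$V_n(A,\psi,K),\qquad V_n(A,2\psi,K),\qquad V_{n'}(A,\psi,C_*K).$$

**Lemma 5.6.** *For large $J$ there is $c_J>0$, independent of $A,\psi,K$ and $Y$, with the following property. If $\mathcal I\subset\mathcal I_m$ contains at least half of $\mathcal I_m$, then*
$$\frac1{|\mathcal I|}\sum_{k\in\mathcal I}\mathbb E[Y\mu(\mathcal W_k)]\ge c_J\,\mathbb E[Y\mu(\mathbb T)]-o_m(1),$$
*where $o_m(1)\to0$ as $m\to\infty$, uniformly in $n,n'\ge2m+2J$.*

*Proof.* We resample the noise so as to remove a band of scales in a ball. At the same time we lower the field in the interior and raise it in a thin boundary layer. The weight then decreases only at points of $\mathcal W_k$.

*Step 1: Resampling.* Put $r=2^{-k}$ and $t=2^{-J}r$. For $y\in t\mathbb Z^d$, let $D_y^-,D_y,D_y^+$ be the balls centered at $y$ with radii $r-30t$, $r-10t$ and $r+20t$.

Let $g_y$ be the field generated by the noise in $B(y,r)\times[2^{-J}t,t]$. It equals $h_{k+J,k+2J}$ on $B(y,r-t)$ and vanishes outside $B(y,r+t)$.

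Define $\varphi_y$ by (2.2), with $t_0=t$. Here $b=-1$ on $B(y,r-20t)$, $b=1$ on the rest of $B(y,r+10t)$, and $b=0$ elsewhere. Then $f_y=\mathcal K\varphi_y$ satisfies $|f_y|\le1$, $|\nabla f_y|\le C/t$, and
$$f_y=-1\text{ on }D_y^-,\qquad f_y=1\text{ on }B(y,r+t)\setminus D_y,\qquad f_y\ge0\text{ off }D_y,\qquad f_y=0\text{ off }D_y^+ .$$
The component of $W$ along $\varphi_y$ contributes $Z_yf_y$ to $h_{k+J}$, where $Z_y$ is Gaussian with variance of order $2^{-dJ}$.

Let $\mathcal E_y$ be the event that:

- $\|g_y\|_\infty\le C_0J$ and $|Z_y|\le1$;
- $|\nabla h_{k+J}|\le2J/t$ on $B(y,r)$;
- all sites in $B(y,r)$ are regular.

By Lemma 2.1, we can choose $C_0=C_0(d,\mathfrak K)$ so that the bound on $g_y$ fails with probability at most $C2^{-2dJ}$.

Resample $Z_y$ and the noise generating $g_y$ independently, and mark the new objects by tildes. The new noise has the original law. Put $M=C_0J+1+1/\zeta$ and
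$$\mathcal N_y=\{\|\tilde g_y\|_\infty\le2^{-J},\ \tilde Z_y\in[M+1,M+2]\}.$$
This event is independent of the original noise. Its probability $\pi_J$ is independent of $k$ and $y$. It is positive, since a centered Gaussian measure charges every ball about the origin.

*Step 2: The effect on area.* Suppose that $\mathcal E_y\cap\mathcal N_y$ occurs. Regularity of sites is unaffected by the resampling. For a site $y'$ within distance $s$ of $D_y$, the oscillation of $\tilde h_{k+2J}$ on $B(y',30s)$ is at most $CM2^{-J/2}$. Hence $D_y\subset\widetilde{\mathcal W}_k$ for large $J$.

The ratio $\vartheta=\tilde w_n/w_n$ satisfies
$$\vartheta\le\tfrac12\text{ on }D_y^-,\qquad\vartheta\ge1\text{ off }D_y,\qquad\vartheta=1\text{ off }D_y^+,\qquad\vartheta^{\pm1}\le\Theta:=Ce^{2\zeta C_0J}.$$
We decrease $\zeta_0$ so that $\Theta2^{-J}\to0$ as $J\to\infty$. Using each minimizer as a competitor for the other problem gives
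$$\tilde V_n\le V_n-\tfrac12\mu(D_y^-)+\Theta\mu(D_y^+\setminus D_y^-),\qquad V_n\le\tilde V_n+\Theta\tilde\mu(D_y).$$
Therefore
$$\tilde\mu(D_y\cap\widetilde{\mathcal W}_k)\ge\Theta^{-1}\big[\tfrac12\mu(D_y^-)-\Theta\mu(D_y^+\setminus D_y^-)\big].\tag{5.8}$$

The variable $Y$ barely changes. Indeed, the two weights agree on the boundary of any enclosure of $B(y,2r)$. Adding such an enclosure to a minimizer shows that, on $\mathcal X_\Lambda$, each of the three variables changes by $O(\Lambda r^{d-1-\delta})$. Choose $\Lambda\to\infty$ slowly with $m$. Then
$$\tilde Y\ge Y_*:=(Y-o_m(1))_+1_{\mathcal X_\Lambda}.$$

*Step 3: Summation.* Multiply (5.8) by $\tilde Y$, take expectations and sum over $y$. A point lies in at most $C2^{dJ}$ of the balls $D_y$, and in at most $C2^{(d-1)J}$ of the layers $D_y^+\setminus D_y^-$. Since resampling preserves the law,
$$\mathbb E[Y\mu(\mathcal W_k)]\ge\frac{c\pi_J}\Theta\,\mathbb E\Big[Y_*\Big(2^{-dJ}\sum_y1_{\mathcal E_y}\mu(D_y^-)-C\Theta2^{-J}\mu(\mathbb T)\Big)\Big].\tag{5.9}$$

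Let $\mathcal G_Q$ consist of (5.3) and the conditions in $\mathcal E_y$ for all $y\in t\mathbb Z^d\cap\mathbb S_Q$, with the gradient condition replaced by $|\nabla h_{k,k+J}|\le J/t$. These events are local. For large $J$, they have probability at least $1-p_0$, and $\mathcal E_y$ holds for all these $y$ whenever $Q$ is good.

Suppose that $Q$ is good and meets $\partial E$. By Lemma 5.3, each of the at least $c2^{dJ}$ lattice points $y\in B(x_Q,r/4)$ satisfies $\mu(D_y^-)\ge c\mu(Q)$. Each $y$ arises from boundedly many cubes. Hence
$$2^{-dJ}\sum_y1_{\mathcal E_y}\mu(D_y^-)\ge c\sum_{Q\text{ good, of side }2^{-k}}\mu(Q),$$
where $c$ is independent of $J$.

On the event of Lemma 5.2, the average of the last sum over $k\in\mathcal I$ is at least $\frac45\mu(\mathbb T)$. For large $J$, this dominates the negative term in (5.9). The exceptional events contribute $o_m(1)$, since $\mu(\mathbb T)\le K|\mathbb T|$. ∎

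*Proof of Proposition 5.1.* Fix $J$ large enough for Lemmas 5.5 and 5.6. By (5.4), each $k$ satisfies
$$\rho_k\le(1-2\beta)C_*\qquad\text{or}\qquad\rho_k^{-1}\le(1-2\beta)c_*^{-1}.$$
Exchanging $n$ and $n'$ exchanges these alternatives. We may therefore assume that, for infinitely many $m$, the first holds on at least half of $\mathcal I_m$ along a subsequence of $(n,n')$.

Combine the two lemmas with the bound $\mu(\mathbb T)\ge V_n(A,2\psi,K)-V_n(A,\psi,K)$. Let $n,n'\to\infty$ and then $m\to\infty$. For a constant $c'>0$ independent of $A,\psi,K$ and $Y$, we get
$$\mathbb E\big[Y\big(C_*V(A,\psi,K)-V'(A,\psi,C_*K)\big)\big]\ge c'\,\mathbb E\big[Y\big(V(A,2\psi,K)-V(A,\psi,K)\big)\big].$$
Since $Y$ is an arbitrary test function of these three variables, the inequality holds a.s. without $Y$ and the expectations. By continuity, it holds for all parameters simultaneously.

Sending $K\to\infty$ gives $F'\le(C_*-c')F$ wherever $F$ is finite. This contradicts the optimality of $C_*$. Hence $c_*=C_*$. ∎

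## 6 Proofs of Theorems 1.1 and 1.2

In this section, we fix the normalization, construct the area measures, and solve the Plateau problem.

### 6.1 The area functional

*Proof of Theorem 1.2, parts 1–5.*

*Step 1: Normalization.* On the torus of side $100$, let $B$ be a unit ball. For a random functional $F$, define
$$\Phi(F)=\sum_{j\ge1}2^{-j}\,\mathbb E\min_E\{F(E,1)+j|E\Delta B|\}.$$
Let $F$ be $\mathcal A_{w_n}$ or a subsequential limit. The function $t\mapsto\Phi(tF)$ is continuous. It tends to $0$ as $t\to0$, since sets of finite area are dense. It tends to $2|B|$ as $t\to\infty$, by compactness and positivity. It is strictly increasing, since for large $j$ the minimizers have positive area.

Choose $t_n$ with $\Phi(t_n\mathcal A_{w_n})=|B|$, and set $\lambda_n=a_n/t_n$. Along any sequence on which $V_n$ converges in law, $t_n$ converges in $(0,\infty)$. In particular, $\lambda_n\asymp a_n$ for large $n$. From now on, $w_n$ denotes $\lambda_n^{-1}e^{\zeta h_n}$.

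All subsequential limits now have the same value of $\Phi$. So $\rho=1$ in Proposition 5.1 when $T=100$. For other $T$, note that Lemma 2.4 lets us cut off a recovery sequence outside any neighborhood of the closure of its limit. The Γ-limit of a subset of $B(0,2)$ thus depends only on the weights in $B(0,4)$, which are the same on all the tori. Hence $\rho=1$ for every $T$.

It follows that $V_n-V_{n'}\to0$ in probability as $n,n'\to\infty$. So $V_n$ converges in probability on every torus. For bounded $E$, define $\mathbf A_h(E)=F(E,1)$, computed on any sufficiently large torus.

*Step 2: Tame subsequences.* By Proposition 4.1 and the inequality $\theta q>d$, the variables
$$\bar X_n=1\vee\sup_{R\ge1}R^{-\theta}X(w_n;B(0,R))$$
are tight. From any sequence of $n$, extract one along which $V_n$ converges a.s. on every torus. Call a further, possibly random, subsequence *tame* if $\bar X_n$ is bounded along it.

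Tame subsequences exist a.s., by Fatou's lemma. By tightness, events which a.s. hold eventually along every tame subsequence have probability tending to one.

Along a tame subsequence, Lemma 2.3 gives compactness, and we have Γ-convergence with recovery sequences in $B(0,R+1)$. Part 1 follows by extracting a convergent subsequence from any sequence of counterexamples. The density and compactness statements in part 2 were noted in Subsection 5.1.

*Step 3: Area measures.* Suppose $\mathbf A_h(E)<\infty$. Let $\nu$ be a weak limit of the area measures of a recovery sequence $E_n$ along a tame subsequence. Suppose $E'_n\to E$ in $L^1_{\rm loc}(U)$, with area measures converging vaguely to $\nu'$ on $U$.

Glue $E_n'$ to $E_n$ with a cutoff $\chi$ compactly supported in $U$. Send $n\to\infty$, and then send the gluing radius to zero. The lower bound in Γ-convergence gives
$$\nu(\mathbb R^d)\le\int\chi\,d\nu'+\int(1-\chi)\,d\nu .$$
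Therefore
$$\nu'\ge\nu\quad\text{on }U.\tag{6.1}$$
In particular, $\int\psi\,d\nu=F(E,\psi)$ for every weight $\psi$. So $\nu$ does not depend on any choices, and we call it $\mathbf A_h(E;\cdot)$. This identity also proves part 4.

By (6.1), the restriction of $\nu$ to $U$ depends only on $E\cap U$, and is unchanged if $E$ is complemented in $U$. Thus $\operatorname{supp}\nu\subset\partial E$. Lemma 2.3, applied to $E_n$, gives the reverse inclusion.

*Step 4: Dependence on $h|_U$.* Let $\mathcal H_U$ be the closed space of $\varphi\in L^2$ such that $\mathcal K\varphi=0$ on $U$. Its orthogonal complement generates $\sigma(h|_U)$.

Fix $\varphi\in\mathcal H_U$. The shifts of $h_n$ induced by $\varphi$ converge to $\mathcal K\varphi$ in $L^2$, by Young's inequality. If we mollify $\varphi$ in space, they converge uniformly. For $U'\Subset U$ and a small mollification radius, the limit vanishes on $U'$.

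By part 4, the area measures on $U'$ are invariant under these mollified shifts. They are therefore invariant under all of $\mathcal H_U$, since shifts act continuously in probability. A function of a Gaussian process which is invariant under a closed subspace of Cameron–Martin shifts is measurable with respect to the complementary component; see [Bog]. Letting $U'$ increase to $U$ proves part 3.

*Step 5: Symmetries.* Invariance under isometries is inherited from $h_n$. Let $\mathbf A^{(s)}$ be the functional built from the rescaled fields $h_{s,n}(2^{-s}\cdot)$. It has the law of $\mathbf A_h$. By part 4, each limit point $\gamma(s)$ of $\lambda_{n-s}/\lambda_n$ satisfies
$$\int e^{-\zeta h_s}\,d\mathbf A_h(2^{-s}E;\cdot)=\gamma(s)2^{-(d-1)s}\mathbf A^{(s)}(E).$$
By non-degeneracy, this determines $\gamma(s)$, so the ratio converges. The function $\log\gamma$ is additive, and it is locally bounded by Proposition 4.1. Hence it is linear, which proves part 5. ∎

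### 6.2 The Plateau problem

In a ball $B$ disjoint from $\Gamma$, the hypersurface $\Sigma_0$ is the boundary of a set $A_B$. There, $\Sigma_E$ agrees with $\partial^e(E\Delta A_B)$ up to an $\mathcal H^{d-1}$-null set.

In the limiting problem, a spanning surface is specified by any bounded Borel set $E$. Suppose that each point outside $\Gamma$ lies in a ball $B$ in which $E\Delta A_B$ agrees with a set of finite $\mathbf A_h$-area. By locality, the corresponding measures define a measure on $\mathbb R^d\setminus\Gamma$. Its total mass is the *$\mathbf A_h$-area* of the surface. In all other cases the area is infinite.

*Proof of Theorem 1.1 and of Theorem 1.2, part 6.*

*Step 1: Removing area near $\Gamma$.* Let $B$ be a ball with $3B\cap\Gamma=\emptyset$, and let $O$ be an enclosure. Replace the local set $E\Delta A_{3B}$ by its difference with $O$. By (2.1), this removes the surface from $B$ and adds at most $\partial^eO$.

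A Whitney cover of $\{0<\operatorname{dist}(\cdot,\Gamma)\le\varrho\}$ has $O(2^{(d-2)j})$ balls of radius about $2^{-j}$. Apply the above operation to all of them. This removes the original surface from the tube and adds area at most $C_\Gamma\bar X_n\varrho^{1-\delta}$. Covering all of $\Sigma_0\setminus\Gamma$ in the same way shows that the least area is at most $C_{\Sigma_0}\bar X_n$.

*Step 2: Existence and confinement.* Minimize first among sets $E$ contained in a very large ball. Let $j$ be an integer such that $B(0,j-1)\supset\Sigma_0$ and $B(0,j+1)$ lies in this ball. If the minimizing surface meets $\partial B(0,j)$, then by Lemma 2.5 it has area at least $c\bar X_n^{-C_1}/j$ within distance $1/4$ of that sphere.

Since $\sum1/j$ diverges, the surface misses one of these spheres, with $j$ bounded in terms of $\bar X_n$ and $\Sigma_0$. Its part outside the sphere is a boundary and could be discarded. By minimality, this part is empty.

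So unconstrained minimizers exist. By the same argument, they all lie in a fixed ball along a tame subsequence.

*Step 3: Limits are minimizers.* Along a tame subsequence, Lemma 2.3 lets us assume that the minimizing sets converge to a set $E$. We may also assume that their area measures $\mu_n$ converge weakly to a measure $\mu$. Cutting off in small balls by Lemma 2.4 shows that the limiting surface has locally finite area. By (6.1), its area measure is at most $\mu$.

Now consider any spanning surface of finite $\mathbf A_h$-area. Outside $\Gamma^{\varrho/2}$, it has recovery sequences in finitely many balls which cover its support. Glue them successively by Lemma 2.4, letting the gluing radius tend to zero slowly. At each stage, Lemma 2.4 bounds the total limiting area from above, and (6.1) bounds the limiting measure from below. So the glued sequence again has the correct limiting measure.

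Take the sets to be empty in $\Gamma^{\varrho/2}$ and apply Step 1. Letting $\varrho\to0$, we see that $\mu(\mathbb R^d)$ is at most the area of the given surface. Hence $E$ is a minimizer for $\mathbf A_h$, its area measure is $\mu$, and $\mu(\Gamma)=0$.

*Step 4: Uniqueness.* Let $f=\mathcal K\varphi$, with $\varphi$ as in (2.2). Let $\mathfrak m(t)$ be the least spanning area for $e^{\zeta tf}\mathbf A_h$. This function is locally Lipschitz, so it is differentiable at a.e. $t$.

By Weyl scaling, shifting $W$ by $t\varphi$ translates $\mathfrak m$ by $t$. The Cameron–Martin theorem and Fubini's theorem now show that $\mathfrak m$ is a.s. differentiable at $0$.

If $\mu$ is the area measure of any minimizer, then $\mathfrak m(t)\le\int e^{\zeta tf}d\mu$, with equality at $t=0$. Thus $\zeta\int f\,d\mu=\mathfrak m'(0)$. Countably many such functions $f$ determine $\mu$.

It follows that $\mu_n\to\mu$ in probability. By locality, $\mu$ is determined by $h$.

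*Step 5: Hausdorff convergence.* Put $S=\operatorname{supp}\mu$. A small loop linking $\Gamma$ crosses $\Sigma_0$ once. The local sets $E\Delta A_B$ therefore cannot all be trivial along it, so the loop meets $S$. Hence $\Gamma\subset S$.

Weak convergence shows that each point of $S$ is a limit of points of $S_n$. Conversely, by (2.3) and Lemma 2.5,
$$\mu_n(B(x,r))\ge c\,r^{d-1+C_1\delta}\qquad\text{for }x\in S_n,\ r\le1\wedge\operatorname{dist}(x,\Gamma),\tag{6.2}$$
where $c>0$ is uniform along a tame subsequence. So every limit point of the $S_n$ lies in $S$. ∎

## 7 Proof of Theorem 1.3

The estimate (6.2) passes to the limit. It gives $\dim_{\mathcal H}S\le d-1+C_1\delta\le d-\frac12$.

For the lower bound, we show that $S$ is rough at a positive fraction of the scales around each point. The principle that roughness increases dimension is familiar for curves [AB, FG] and for uniformly non-flat sets [Dav]. We prove the version we need in Lemma 7.2. Constants in this section may depend on $\zeta$.

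### 7.1 Obstacles

**Lemma 7.1.** *For $p>0$ and $\Lambda_2\ge1$, there is $\sigma>0$ such that the following holds for large $n$. There is an event of probability at least $1-p$, determined by the noise over $B(0,4)$, with the following property.*

*On this event, every hyperplane meeting $B(0,1)$ passes within distance $\sigma$ of a point $y\in B(0,2)$ such that $\partial E\cap B(y,2\sigma)=\emptyset$. Here $E$ is any set which is $0$-minimal in $B(0,3)$ for a weight $\psi w_n$ with $\sup\psi\le\Lambda_2\inf\psi$.*

*Proof.* Let $j_0$ be a large constant, let $j$ be much larger, and put $s=2^{-j-j_0}$. By Lemma 2.1, with probability tending to one as $j\to\infty$, the oscillation of $h_j$ on every ball $B(y,30s)$ with $|y|\le2$ is at most $D=C2^{-j_0}\sqrt j$.

By (2.2), there is a shift of bounded norm which adds to $h_{j,j+j_0}$ a function $f_y$ equal to $1$ on $B(y,4s)$ and to $0$ outside $B(y,8s)$. Call $y$ an *obstacle* if
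$$X(w_n^{[j+j_0]};B(y/s,20))\le C\qquad\text{and}\qquad|h_{j,j+j_0}-Mf_y|\le C_{j_0}\text{ on }B(y,30s).$$
By independence and the Cameron–Martin formula, this has probability at least $ce^{-CM^2}$.

Suppose that $y$ is an obstacle and $\partial E$ meets $B(y,s)$. In the natural local unit, Lemma 2.5 shows that $E$ has area at least $ce^{\zeta(M-C_1D)}$ in $B(y,2s)$. Covering the sphere of radius $12s$ by enclosures and using (2.4) bounds this area by $Ce^{\zeta D}$. These bounds are incompatible when $M=(C_1+1)D+C'$, with $C'=C'(\Lambda_2,j_0)$.

For this $M$, if $j_0$ and then $j$ are large, the obstacle probability is at least $2^{-j/2}$. Obstacle events at mutual distance at least $4\cdot2^{-j}$ are independent. A given unit segment therefore contains an obstacle, except with probability $\exp(-c2^{j/2})$.

Take a union bound over the $2^{O(j)}$ segments in an $s/10$-net, and put $\sigma=s/2$. ∎

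### 7.2 From roughness to dimension

Fix $\sigma>0$. Call $k$ a *rough scale* for $E$ at $x$ if, with $r=2^{-k}$, there is $x'$ with $|x'-x|\le3R_0r$ such that:

- (a) both $E$ and its complement have volume at least $\sigma r^d$ in $B(x',r/4)$;
- (b) every hyperplane meeting $B(x',r/4)$ passes within distance $\sigma r$ of a point $y$ such that $|y-x'|\le3r$ and $1_E$ is a.e. constant on $B(y,2\sigma r)$.

**Lemma 7.2.** *Let $U$ be an open set meeting $\partial E$. Suppose that for all large $m$ and all $x\in\partial E\cap U$, at least nine tenths of the $k\in\mathcal I_m$ are rough at $x$. Then $\dim_{\mathcal H}(\partial E\cap U)\ge d-1+c(\sigma,d)$ for some $c(\sigma,d)>0$.*

*Proof.* Let $P_t$ denote convolution with the Gaussian density of variance $t$, and let $u=1_E$. Put
$$G_k=\nabla P_{4^{-k}}u,\qquad\bar G_k=P_{3\cdot4^{-k-1}}|G_{k+1}| .$$
Then $|G_k|\le\bar G_k\le C2^k$.

*Step 1: Strict inequality at rough scales.* We claim that for every $\Lambda_3$ there is $c_3>0$ such that
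$$\bar G_k(y)-|G_k(y)|\ge c_32^k\qquad\text{if }k\text{ is rough at }x\text{ and }|y-x|\le\Lambda_32^{-k}.\tag{7.1}$$
Otherwise, rescale a sequence of counterexamples and take a weak-$*$ limit $u_\infty$. Equality holds in the triangle inequality, so $\nabla P_{1/4}u_\infty$ is everywhere parallel to one vector $e$. Since $P_{1/4}$ is injective, $u_\infty$ depends only on $e\cdot y$.

Property (b) passes to the limit and forces $u_\infty\equiv0$ or $u_\infty\equiv1$ on $B(x',1/4)$. This contradicts (a).

*Step 2: A random point of $\partial E$.* Choose $x_0\in\partial E\cap U$ and a large rough scale at $x_0$. Rescale so that this scale is $k=0$. Then $U$ contains as large a ball about $x_0$ as we wish, and $\bar G_0(x_0)\ge c$ by (7.1).

Under $\mathbf P$, let the increments $x_{k+1}-x_k$ be independent Gaussians of variance $3\cdot4^{-k-1}$. Define a law $\mathbf Q$ by giving its density up to time $m$:
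$$\prod_{k<m}\frac{|G_{k+1}(x_{k+1})|}{\bar G_k(x_k)}=\frac{|G_m(x_m)|}{\bar G_0(x_0)}\prod_{1\le k<m}\frac{|G_k(x_k)|}{\bar G_k(x_k)}\le C2^m.\tag{7.2}$$
By (7.2) and Gaussian tails, there is $C_4$ such that the event
$$\mathcal B=\Big\{\sum_{k<m}4^k|x_{k+1}-x_k|^2\le C_4m\text{ for all }m\Big\}$$
has $\mathbf Q$-probability at least $1/2$.

On $\mathcal B$, the sequence converges to a point $x_\infty\in U$, and $|x_k-x_\infty|\le C\sqrt{k+1}\,2^{-k}$. Moreover, for a suitable $\Lambda_3$, we have $|x_k-x_\infty|\le\Lambda_32^{-k}$ for all but $m/100$ of the $k\le2m$.

By (7.2), $\mathbf Q[|G_m(x_m)|\le2^{-m}]\le C2^{-m}$. On the other hand, $G_m$ decays superexponentially near any point outside $\partial E$. The Borel–Cantelli lemma thus gives $x_\infty\in\partial E$, $\mathbf Q$-a.s. on $\mathcal B$.

*Step 3: Mass distribution.* On $\mathcal B$, for large $m$, (7.1) applies at $x_k$ for at least $m/20$ values of $k<2m$. So the density at time $2m$ is at most $C2^{2m}e^{-cm}$. Under $\mathbf P$, the point $x_{2m}$ has a bounded density. Hence, for every $y$,
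$$\mathbf Q\big[\mathcal B\cap\{x_\infty\in B(y,2^{-2m})\}\big]\le Cm^{d/2}2^{-2m(d-1)}e^{-cm}.$$
The mass distribution principle completes the proof. ∎

*Proof of the lower bound in Theorem 1.3.* Let $\mathcal G_Q$ consist of (5.3), with $n'=n$, and the events of Lemma 7.1 for $w_n^{[k]}$. We center the latter at the points of an $r/2$-net of $\partial B(z_Q,2R_0r)$, and choose $\Lambda_2$ in terms of $\Lambda_1$. For small $p$, Lemma 5.2 applies.

Fix $R$. Let $m_n$ be the least integer such that the conclusion of Lemma 5.2 holds in $B(0,R)$ for all $m\in[m_n,n/3]$. These variables are tight. So a.s. there is a tame subsequence along which $m_n$ is bounded and the minimizing sets converge.

Consider a ball in $B(0,R)\setminus\Gamma$. There, $S_n$ is the boundary of a $0$-minimal set. If $Q$ is a small good cube meeting $S_n$, the proof of Lemma 5.3 provides a point $x_Q\in S_n$. With $x'=x_Q$, Lemma 2.5 gives (a) and Lemma 7.1 gives (b). Here $\sigma$ can be taken as small as (a) requires.

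Both properties are preserved under $L^1$ convergence. Since $S_n\to S$ in the Hausdorff distance, Lemma 7.2 applies near every point of $(S\setminus\Gamma)\cap B(0,R)$.

Finally, $R$ is arbitrary, and every open set meeting $S$ meets $S\setminus\Gamma$ because $\mu(\Gamma)=0$. ∎

## 8 Open problems

**Range of parameters.** We used the smallness of $\xi$ mainly to compare enclosing and bisecting areas. Small balls should become uniformly cheap to enclose when $\widehat Q>\sqrt{2d}$. We do not know whether this condition also implies that bisecting areas are comparable to enclosing areas.

**Problem 8.1.** Determine the full range of $\xi$ for which Theorems 1.1 and 1.2 hold.

**Other codimensions and symmetries.** Our gluing and convexity arguments use the fact that a hypersurface locally bounds a set.

**Problem 8.2.** Construct $k$-dimensional minimal surfaces for $2\le k\le d-2$.

**Problem 8.3.** Show that $\mathbf A_h$ is covariant under Möbius transformations, with charge $\widehat Q$.

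**Geometry of the surfaces.** Proposition 4.1 allows $\delta\to0$ as $\xi\to0$. By (6.2), the dimension of $S$ therefore tends to $d-1$ in this limit.

**Problem 8.4.** Find the asymptotics of $\dim_{\mathcal H}S-(d-1)$ as $\xi\to0$. Is $S$ a topological manifold when $d=3$? Is its internal metric finite for the subsequential limits of [DGZ]?

## A Index of notation

- $\mathcal A_w$: weighted area; Subsection 2.1.
- $H_w$, $I_w$, $X$: enclosing area, bisecting area, regularity constant; Definition 2.2.
- $a_n$, $w_n$, $w_n^{[k]}$, $\theta$: normalization, weights and a fixed exponent; Section 4.
- $V_n$, $F$: penalized minimum and its Γ-limit; Subsection 5.1.
- $\mathcal I_m$, $\mathbb S_Q$, $g_Q$: scales, shell and local unit of area; Subsection 5.2.
- $\mathcal W_k$, $\rho_k$: windows and the ratio of areas in them; Subsection 5.4.
- $\lambda_n$, $\bar X_n$: final normalization and global regularity constant; Subsection 6.1.
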